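\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vv}{\mathrm{v}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{thma}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Translators of entropy two]{Translating solitons of entropy two\\ and infinite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given two vertical planes in $\R^3$ that cross, we construct a connected, properly embedded translating soliton which converges to their union as the height tends to infinity. It has entropy exactly two, infinite genus and unbounded curvature. Thus an embedded translator of entropy less than three need not be convex, and finite entropy bounds neither the genus nor the curvature.
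\end{abstract}

\maketitle

\section{Introduction}

A surface $M\subset\R^3$ is a \emph{translating soliton}, or \emph{translator}, if its mean curvature vector satisfies
$$\mathbf H=\vv^\perp,\qquad \vv=(0,0,1).$$
This means that the surfaces $M+t\vv$ move by mean curvature. The complexity of $M$ is measured by its \emph{entropy}
$$\lambda(M):=\sup_{q\in\R^3,\ \tau>0}\ \frac1{4\pi\tau}\int_M e^{-|x-q|^2/4\tau}.$$
Vertical planes have entropy $1$ and the bowl soliton has entropy $\sqrt{2\pi/e}$. The grim reaper cylinders, tilted or not, and the $\Delta$-wings have entropy $2$. These are all the convex translators \cite{himw}. Chini \cite{chini} proved that a complete embedded translator with $\lambda<3$ is convex, provided that it is simply connected and lies in a slab. This leaves the question whether the entropy bound alone forces convexity. We show that it does not.

To state the result we need some notation. The \emph{axis} is the $x_3$-axis, $\rho$ is the distance from it, and the \emph{mirrors} are the planes $\Pi_1=\{x_1=0\}$ and $\Pi_2=\{x_2=0\}$. Up to a rigid motion preserving $\vv$, the union of two crossing vertical planes is the \emph{cross}
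$$\X=\X_\theta:=\big\{x\in\R^3:|x_2|\cos\theta=|x_1|\sin\theta\big\},\qquad 0<\theta<\pi/2 .$$
As a varifold, $\X$ always has multiplicity one.

\begin{definition}\label{def:asym}
A translator $M$ is asymptotic to $\X$ at the top if, as $t\to+\infty$,
\begin{enumerate}[\rm(a)]
\item the surfaces $M-t\vv$ converge to $\X$ as varifolds, and
\item $\sup\{\dist(x,\X):x\in M,\ x_3\ge t\}$ tends to zero.
\end{enumerate}
\end{definition}

By Allard's theorem, the convergence in (a) is smooth away from the axis.

\begin{thma}
For every $\theta\in(0,\pi/2)$ there is a smooth, connected, properly embedded translator $M\subset\R^3$ without boundary, symmetric in both mirrors, such that:
\begin{enumerate}[\rm(a)]
\item $M$ is asymptotic to $\X_\theta$ at the top;
\item $\lambda(M)=2$, and $\tau^{-1/2}(M-\tau\vv)\to\X_\theta$ as varifolds when $\tau\to\infty$;
\item the genus of $M\cap\B_1(t\vv)$ and the supremum of $|A|$ on $M\cap\B_1(t\vv)$ tend to infinity as $t\to+\infty$.
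\end{enumerate}
In particular, $M$ is not convex and lies in no slab.
\end{thma}

Here $A$ is the second fundamental form and $\B_r(p)$ is the open ball of radius $r$ about $p$.

\begin{remark}
We compare the theorem with earlier work.
\begin{enumerate}[\rm(a)]
\item The structure theory of Gama, Mart\'in and M{\o}ller \cite{gmm} for translators of finite entropy assumes finite genus and confinement to a slab. Both assumptions fail for our examples. The value $2$ is the least possible: by Theorem \ref{thm:allard} below, applied to sequences of translates, a properly embedded translator with $\lambda<2$ has bounded curvature.
\item Nguyen \cite{ng1,ng2} and D\'avila, del Pino and Nguyen \cite{ddn} desingularized intersecting translators by means of Scherk surfaces. Their examples have entropy at least $3$. In such constructions the Scherk surface is placed perpendicular to $\vv$, a feature pointed out in \cite{periodic}. Our handles line up in the direction of $\vv$ and shrink as they go up. The proof involves no gluing.
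\item Bi \cite{bi}, extending work of Meeks and Wolf \cite{mw}, recently showed that the only connected, properly embedded minimal surfaces in $\R^3$ with density two at infinity are the catenoid and the singly periodic Scherk surfaces. Our examples are translating counterparts of the Scherk surfaces. We make no claim about their uniqueness.
\end{enumerate}
\end{remark}

The guiding idea comes from the characterization of the grim reaper cylinder by Mart\'in, P\'erez-Garc\'ia, Savas-Halilaj and Smoczyk \cite{mpss}. They slide a translator along the axis of a cylinder outside which it has planar wings, and extract limits with the same wings. They control these limits with barriers, Alexandrov reflection and a compactness theorem of White. We use this scheme along a vertical axis, and for existence instead of uniqueness.

We start from surfaces spanning four vertical lines which are minimal for a periodic weight $e^{\varphi(x_3)}$. We call them towers. They are translators at the heights where $\varphi'=1$. A parity argument shows that there are towers with arbitrarily many handles. Sliding them vertically, we find a long stretch that looks like the cross and, below it, a stretch that looks like two parallel strips. We place the origin where the first stretch ends and send the four lines to infinity. Barriers keep the limit near the cross at positive heights, and this gives entropy $2$. A singular point would have density $2$ and would force the limit to be the cross itself, which the choice of origin excludes.

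Section \ref{sec:tools} collects the general tools. In Section \ref{sec:towers} we construct the towers and study their limits. Section \ref{sec:proof} contains the proof of the theorem.

\section{Two compactness theorems and a parity principle}\label{sec:tools}

\subsection{Weighted minimal surfaces}
Let $\varphi=\varphi(x_3)$ be smooth. A surface $S$ is \emph{$\varphi$-minimal} if it is minimal for the metric $e^{\varphi}\langle\cdot,\cdot\rangle$, that is, if $\mathbf H=\varphi'\vv^\perp$. Translators are the case $\varphi'=1$, as observed by Ilmanen \cite{ilmanen}.

Unless stated otherwise, all geometric quantities are euclidean. We write $\nu=(\nu_1,\nu_2,\nu_3)$ for a unit normal, $\eta$ for the outer conormal, $D$ for ambient derivatives, and $\nabla,\Delta$ for the operators of $S$. With $\cL:=\Delta+\varphi'\langle\nabla x_3,\nabla\,\cdot\,\rangle$ we have
\begin{equation}\label{eq:coord}
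\cL x_1=\cL x_2=0,\qquad \cL x_3=\varphi',\qquad \Delta x_3=\varphi'\nu_3^2 .
\end{equation}
For a $C^1$ vector field $Y$ with compact support on $S$,
\begin{equation}\label{eq:var}
\int_S\big(\dv_SY+\varphi'Y_3\big)e^\varphi=\int_{\partial S}\langle Y,\eta\rangle e^\varphi .
\end{equation}
By the \emph{tangency principle} we mean the strong maximum principle and Hopf's boundary lemma for $\varphi$-minimal surfaces.

\subsection{Compactness theorems}

\begin{theorem}[White \cite{wcomp}]\label{thm:white}
Let $S_i$ be properly embedded surfaces without boundary in a $3$-manifold, minimal for metrics $g_i$ that converge smoothly to $g$. Suppose that area and genus are locally uniformly bounded. Then a subsequence converges, with finite multiplicity and smoothly outside a discrete set, to a smooth properly embedded $g$-minimal surface. Along components of multiplicity one the convergence is smooth everywhere.
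\end{theorem}

When the genus is unbounded we use varifolds. We denote by $\Theta(V,p)$ the density of $V$ at $p$.

\begin{theorem}[Allard \cite{allard}]\label{thm:allard}
Let $S_i$ be properly embedded surfaces without boundary in an open subset of $\R^3$, with $|\mathbf H|\le1$ and locally uniformly bounded area. Then a subsequence converges to an integral varifold $V$, and locally in the Hausdorff sense to its support. Near a point of the support with $\Theta(V,p)<2$, the $S_i$ are eventually single graphs converging in $C^1$. If they are translators, this convergence is smooth.
\end{theorem}

Allard's regularity theorem requires $\Theta(V,p)=1$. We recall the standard reason why $\Theta(V,p)<2$ suffices (compare \cite[Section 2]{bi}). The link of a tangent cone at $p$ is a geodesic net \cite{aa} with densities less than $2$. So it has multiplicity one and only triple junctions. The cone is a limit of rescalings of the $S_i$. A small circle around a triple ray would therefore cross a surface without boundary transversally in exactly three points, which is impossible. Hence the link is a great circle.

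\subsection{The parity principle}
We count minimal surfaces modulo two, following White \cite{wspace}. The use of symmetries to compute such counts is due to Hoffman and White \cite{hw}.

Let $G$ be a finite group of diffeomorphisms of a closed $3$-manifold. For a $G$-invariant metric $g$, let $\mathcal M(g)$ be the space of closed, embedded, $G$-invariant, $g$-minimal surfaces, with the smooth topology. By \cite{wbumpy}, a generic smooth $G$-invariant metric is \emph{bumpy}: no closed immersed minimal surface has a non-zero Jacobi field, equivariant or not.

Let $\mathcal K$ be a compact open subset of $\mathcal M(g)$. Cover it by finitely many small $C^{2,\alpha}$-balls of invariant normal graphs, so that the closure of their union $\mathcal U$ contains no other element of $\mathcal M(g)$. For an invariant metric $g'$ near $g$, put $\mathcal K(g'):=\mathcal M(g')\cap\mathcal U$. By Schauder estimates this set is compact, and its elements subconverge to elements of $\mathcal K$ as $g'\to g$.

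\begin{theorem}\label{thm:parity}
For invariant bumpy metrics $g'$ close to $g$, the set $\mathcal K(g')$ is finite, and the parity of its cardinality depends only on $\mathcal K$. We call it the parity of $\mathcal K$. If it is odd, then $\mathcal K\ne\emptyset$.

Let $g_t$, $0\le t\le1$, be a smooth path of invariant metrics. If $\bigcup_t\{t\}\times\mathcal K_t$ is compact and open in $\bigcup_t\{t\}\times\mathcal M(g_t)$, then $\mathcal K_0$ and $\mathcal K_1$ have the same parity.
\end{theorem}

\begin{proof}
On equivariant normal fields the Jacobi operator is Fredholm of index zero. For a bumpy metric it is invertible, so $\mathcal K(g')$ is discrete, hence finite. A conformal variation of the metric by an invariant function $\psi$ changes the mean curvature of a minimal surface by a multiple of $(D\psi)^\perp$. Every smooth equivariant normal field is of this form, because the surface is embedded. So the linearization in the pair (metric, surface) is onto.

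By the Sard--Smale theorem, a path with bumpy endpoints can be perturbed, keeping its endpoints, so that the solutions along it form a one-manifold. For paths close to $g_t$, the part of this manifold near $\bigcup_t\{t\}\times\mathcal K_t$ is compact. It thus has an even number of boundary points. The constant path shows that the parity is well defined.
\end{proof}

\subsection{The Gaussian kernel}
For $p\in\R^3$, $\sigma\ge0$ and $\tau>0$, let
$$E(x,\tau):=\frac1{4\pi\tau}\,e^{-|x-p+\sigma\tau\vv|^2/4\tau}.$$
For every plane $P$ with unit normal $\nu$, direct differentiation gives
\begin{equation}\label{eq:kernel}
\dv_PDE+\sigma\,\partial_3E=\partial_\tau E-\frac{\langle x-p+\sigma\tau\vv,\nu\rangle^2}{4\tau^2}\,E .
\end{equation}
A \emph{translating varifold} is an integral varifold $V$ in $\R^3$, of quadratic area growth, that satisfies \eqref{eq:var} with $\varphi=x_3$ and no boundary term. For such $V$ put
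$$\Phi_p(\tau):=\frac1{4\pi\tau}\int e^{-|x-p-\tau\vv|^2/4\tau}\,dV .$$
Then $\Phi_p(0^+)=\Theta(V,p)$ and $\lambda(V)=\sup_{p,\tau}\Phi_p(\tau)$. Taking $\sigma=1$ and $Y=DE$ gives Huisken's monotonicity formula \cite{huisken}:
\begin{equation}\label{eq:huisken}
\Phi_p'(\tau)=\frac1{4\pi\tau}\int\frac{\langle x-p+\tau\vv,\nu\rangle^2}{4\tau^2}\,e^{-|x-p-\tau\vv|^2/4\tau}\,dV .
\end{equation}

\section{An existence result for towers and their limits}\label{sec:towers}

Let $a,b,T>0$, and let $\varphi$ be smooth, even and $2T$-periodic. Write $(a,b)=R(\cos\theta,\sin\theta)$. Let $\cC=[-a,a]\times[-b,b]\times\R$, and let $\Gamma$ be the union of the four edges of this column. Note that $\Gamma\subset\X$.

\begin{definition}
A tower of order $N\ge1$ is a connected, properly embedded, $\varphi$-minimal surface $S\subset\cC$ with boundary $\Gamma$ such that:
\begin{enumerate}[\rm(a)]
\item $S$ is invariant under translation by $2T\vv$ and under reflection in each of the three coordinate planes;
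\item $S$ meets the axis at exactly $N$ points with $0<x_3<T$.
\end{enumerate}
Its quarter is $\Sigma:=S\cap\{x_1\ge0,\ x_2\ge0\}$.
\end{definition}

A connected embedded surface meets a plane of symmetry orthogonally, unless it lies in that plane. So the tangent plane of a tower at a point of the axis is horizontal, and no such point has height $0$ or $T$.

\begin{lemma}\label{lem:shape}
Let $S$ be a tower of order $N$.
\begin{enumerate}[\rm(a)]
\item For $k=1,2$, the set $S\cap\{x_k>0\}$ is a graph over part of $\Pi_k$, and $\nu_k\ne0$ on it.
\item Each slice $\Sigma\cap\{x_3=t\}$ is a single arc from a point $\gamma(t)\in\Pi_1\cup\Pi_2$ to $(a,b,t)$, along which $x_1$ and $x_2$ increase strictly. In particular $\nu_1\nu_2\le0$ on $\Sigma$.
\item The curve $\gamma$ is continuous, and it changes from one mirror to the other exactly when it meets the axis. Modulo its period, $S$ has Euler characteristic $-2N$.
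\end{enumerate}
\end{lemma}

\begin{proof}
We work modulo the period, so that $S$ is compact. By \eqref{eq:coord} and the maximum principle, the interior of $S$ lies in the interior of $\cC$. By Hopf's lemma, $S$ is transversal to the faces of $\cC$ along $\Gamma$. A vertical circle in an open face misses $S$, so $S$ divides the column into two regions. Let $\Omega$ be the one adjacent to the faces $x_2=\pm b$.

We apply Alexandrov reflection as in \cite{schoen}. For $c$ slightly less than $a$, transversality shows that the reflection of $\Omega\cap\{x_1>c\}$ in the plane $x_1=c$ lies in $\Omega$. Now decrease $c$. While $c>0$, the reflected edges lie in the open faces $x_2=\pm b$, which miss $S$. Reflected interior points miss $\Gamma$. So the process can stop at some $c>0$ only through an interior contact, or through a point of $S\cap\{x_1=c\}$ with $\nu_1=0$. In either case the tangency principle shows that the reflection of a component of $S\cap\{x_1>c\}$ lies in $S$. This is impossible, since by the maximum principle that component contains an edge. Hence the process reaches $c=0$. This proves (a) for $k=1$, and the case $k=2$ is the same.

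By (a), the set $S\cap\{x_3=t,\ x_1>0,\ x_2>0\}$ is a one-manifold, and $x_1,x_2$ are strictly monotone on each of its components. The component through $(a,b,t)$ ends on a mirror. Along it either $x_1$ takes all values in $(0,a]$, or $x_2$ takes all values in $(0,b]$. So by (a) there is no other component. A point of the slice that lies on a mirror but not on the axis is a limit of this component, again by (a). The same holds for a point on the axis: otherwise it would be a strict local extremum of $x_3$, and nearby slices would have a second component. This proves (b).

The set $\Sigma\cap(\Pi_1\cup\Pi_2)$ is compact and has one point at each height, so $\gamma$ is continuous. Near a point of the axis, $\Sigma$ is a quarter disc with one side in each mirror. So $\gamma$ changes mirror there. Thus $S$ consists of four annuli glued along $4N$ arcs with $2N$ vertices, and (c) follows.
\end{proof}

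We call $\varrho(t):=\rho(\gamma(t))$ the \emph{opening} of $S$ at height $t$. Let $\nu_\vartheta$ be the component of $\nu$ along the horizontal circles about the axis. By Lemma \ref{lem:shape}, the map $(\rho,x_3)$ sends $\Sigma$ bijectively onto $\{\varrho(x_3)\le\rho\le R\}$. Its Jacobian is $|\nu_\vartheta|$. Hence, for $\chi\ge0$,
\begin{equation}\label{eq:proj}
\int_S\chi(\rho,x_3)\,|\nu_\vartheta|=4\int_\R\int_{\varrho(t)}^R\chi(\rho,t)\,d\rho\,dt .
\end{equation}

\begin{lemma}\label{lem:area}
Every tower $S$ has the following properties.
\begin{enumerate}[\rm(a)]
\item For $r\le1$ we have $\area(S\cap\B_r(p))\le Cr^2$, where $C$ depends only on $\max|\varphi'|$.
\item Suppose that $r\ge1$, that $\B_{2r}(p)$ misses $\Gamma$, and that $\varphi'=1$ on this ball. Then, with a universal constant $C$,
$$\int_{S\cap\B_r(p)}\nu_3^2\le Cr,\qquad \area(S\cap\B_r(p))\le Cr^2 .$$
\item The flux $F(t):=\int_{\Sigma\cap\{x_3=t\}}|\nabla x_3|$ satisfies $0\le F\le a+b$ and
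$$F(t_2)-F(t_1)=\int_{\Sigma\cap\{t_1<x_3<t_2\}}\varphi'\nu_3^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:shape}(a), for $k=1,2$, the integral of $|\nu_k|$ over the part of $S$ that projects into a disc of radius $r$ in $\Pi_k$ is at most $2\pi r^2$.

(a) Let $\zeta(x_1)$ be non-decreasing, with $|\zeta|\le2r$ and with $\zeta'=1$ on $[p_1-r,p_1+r]$. Let $\chi(x_2,x_3)$ be a cutoff at scale $r$ which equals $1$ on the disc of radius $r$ about $(p_2,p_3)$. For $Y=(\zeta\chi,0,0)$,
$$\dv_SY=\zeta'\chi\,(1-\nu_1^2)-\zeta\nu_1\langle D\chi,\nu\rangle .$$
Normalize $\varphi(p_3)=0$. In \eqref{eq:var}, the last term and the boundary term contribute at most $Cr^2$. So $\int_{S\cap\B_r(p)}(1-\nu_1^2)\le Cr^2$. Finally, $1\le(1-\nu_1^2)+|\nu_1|$.

(b) Multiply $\Delta x_3=\nu_3^2$ by a cutoff for $\B_r(p)\subset\B_{2r}(p)$ and integrate by parts. Since $|\nabla x_3|\le|\nu_1|+|\nu_2|$, the first bound follows. The second follows from $1\le|\nu_1|+|\nu_2|+\nu_3^2$.

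(c) Each slice has length at most $a+b$. The conormal of $\Sigma$ is horizontal, so the identity is the divergence theorem applied to \eqref{eq:coord}.
\end{proof}

\begin{lemma}\label{lem:exist}
If $N$ is a power of $2$, then a tower of order $N$ exists for all data $(a,b,T,\varphi)$.
\end{lemma}

\begin{proof}
Consider the torus obtained from $\R^3$ by dividing by the vectors $(2a,2b,0)$, $(2a,-2b,0)$ and $2T\vv$. Give it the metric $g=e^\varphi\langle\cdot,\cdot\rangle$, and let $G$ be generated by the three coordinate reflections.

The half-turn about an edge of $\cC$ maps a tower to one of its translates by $(\pm2a,\pm2b,0)$. By Schwarz reflection, a tower therefore projects to a smooth element of $\mathcal M(g)$. Its full lift to $\R^3$ lies in a checkerboard of columns that meet only along edges. Let $\mathcal T_N\subset\mathcal M(g)$ be the set of towers of order $N$ with $\gamma(0)\in\Pi_2$. We identify the tori of different data by scaling the coordinates.

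\smallskip
\emph{The parity of $\mathcal T_N$ is defined and does not depend on the data.} We check the hypotheses of Theorem \ref{thm:parity} along any smooth path of data.

For openness, consider an invariant minimal surface close to a tower. It is an equivariant normal graph. It contains the edges, because the half-turn about an edge belongs to $G$ and reverses the normal along that edge. Cut along the edges, it lifts to a periodic surface with boundary $\Gamma$, which lies in $\cC$ by the maximum principle. The number of points on the axis and the condition on $\gamma(0)$ persist by transversality.

For compactness, take a sequence in $\mathcal T_N$ with convergent data. Area and genus are bounded by Lemmas \ref{lem:shape} and \ref{lem:area}. So Theorem \ref{thm:white} gives a smooth embedded limit, which contains the edges. By the maximum principle, each of its components meets an edge, and hence contains it.

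Take a point of that edge near which the convergence is smooth. There the approximating surfaces consist of disjoint sheets, all lying in two opposite quadrants about the edge. The limit is invariant under the half-turn, so each sheet has points in both quadrants. Being connected, each sheet meets the edge. But the edge lies in a single sheet. Thus the multiplicity is one, the convergence is smooth everywhere, and the limit belongs to $\mathcal T_N$.

\smallskip
\emph{The sets $\mathcal T_{2N}$ and $\mathcal T_N$ have the same parity.} Take $\varphi=0$, and let $\iota$ be the translation by $T\vv$. It commutes with $G$. It preserves $\mathcal T_{2N}$, since $\gamma$ changes mirror an even number of times in $(0,T)$. Choose a nearby bumpy metric $g'$ invariant under $G$ and $\iota$. Then $\iota$ is an involution of the finite set $\mathcal T_{2N}(g')$, so it suffices to count its fixed points.

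The fixed points of $\iota$ in $\mathcal T_{2N}$ are exactly the lifts of the elements of $\mathcal T_N$ for the data $(a,b,T/2,0)$. The metric $g'$ descends to a bumpy metric on the torus of those data. Hence the fixed points in $\mathcal T_{2N}(g')$ correspond to the elements of $\mathcal T_N(g')$.

\smallskip
\emph{The parity of $\mathcal T_1$ is odd.} Take $\varphi=0$ and $a=b$, and now let
$$\iota(x_1,x_2,x_3)=(x_2,x_1,T-x_3).$$
This involution normalizes $G$ and preserves $\mathcal T_1$. Let $G'$ be generated by $G$ and $\iota$.

Suppose that $S\in\mathcal T_1$ is fixed by $\iota$. The slice of $\Sigma$ at height $T/2$ is an increasing arc that is symmetric in the diagonal, so it is the diagonal. By Lemma \ref{lem:shape}, the part of $S$ with $x_1\ge0$ and $|x_3|\le T/2$ is then a minimal graph $x_1=u(x_2,x_3)$ over $[-a,a]\times[-T/2,T/2]$, with boundary values $|x_2|$. This Dirichlet problem has exactly one solution, and $|x_2|<u<a$ in the interior. Conversely, reflecting this graph in its six boundary segments generates a classical CLP surface of Schwarz, whose part in $\cC$ is an element of $\mathcal T_1$ fixed by $\iota$. So $\iota$ has exactly one fixed point in $\mathcal T_1$.

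A $G'$-equivariant Jacobi field on this surface vanishes on the six segments, since they are axes of half-turns in $G'$. On the graph, $\nu_1$ is a Jacobi function without interior zeros which does not vanish identically on the boundary. So the graph is strictly stable, and the Jacobi field is zero. By the implicit function theorem, for every nearby $G'$-invariant metric $g'$, exactly one element of $\mathcal T_1(g')$ is fixed by $\iota$. Taking $g'$ bumpy shows that the parity is odd.

Hence $\mathcal T_N$ has odd parity whenever $N$ is a power of $2$.
\end{proof}

The next lemma controls limits of vertical translates with no bound on the genus. Its proof is a monotonicity argument with boundary, in the spirit of Ekholm, White and Wienholtz \cite{eww}.

\begin{lemma}\label{lem:limit}
Fix $a$ and $b$. Let $S_i$ be vertical translates of towers, and suppose that $S_i$ is $\varphi_i$-minimal with $|\varphi_i'|\le1$. Assume one of the following.
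\begin{enumerate}[\rm(I)]
\item $\varphi_i'$ converges locally uniformly to a constant $\sigma\in[0,1]$.
\item $S_i$ is symmetric in the plane $x_3=0$, and $\varphi_i'\to-\operatorname{sign}x_3$ locally uniformly on $\R\setminus\{0\}$.
\end{enumerate}
Then a subsequence converges to an integral varifold $V$. Either $V=\X\cap\cC$, or $\Theta(V,p)<2$ at every point $p$ of the axis.
\end{lemma}

\begin{proof}
Normalize $\varphi_i(0)=0$, so that $\varphi_i$ tends to $\varphi=\sigma x_3$ or to $\varphi=-|x_3|$. The areas are bounded per unit height by Lemma \ref{lem:area}(a), and the first variations are locally bounded. So a subsequence converges to an integral varifold $V$ by \cite{allard}. We may assume that the conormals converge weakly to a horizontal field $\eta$ on $\Gamma$ with $|\eta|\le1$. Then \eqref{eq:var} holds for $V$; in case (II) it holds for fields with $Y_3=0$ on $\{x_3=0\}$.

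Fix a point $p$ of the axis. We first construct a test field $Y$.

\smallskip
\emph{Case }(I). Let $Y:=\int_0^\infty DE\,d\tau$. If $\sigma=0$, then $Y=-(x-p)/(2\pi|x-p|^2)$. If $\sigma>0$, then $Y$ is the gradient of
\begin{equation}\label{eq:green}
\frac1{2\pi}\,e^{-\sigma(x_3-p_3)/2}K_0\big(\sigma|x-p|/2\big),
\end{equation}
where $K_0$ is the modified Bessel function. By \eqref{eq:kernel} and the standard asymptotics of $K_0$, the field has the following properties.
\begin{enumerate}[\rm(i)]
\item $\dv_PY+\varphi'Y_3=-Q(x,\nu)$ with $Q\ge0$. If $Q=0$, then $\langle x-p,\nu\rangle=0$; if moreover $\varphi$ is not constant, then $\nu_3=0$.
\item The horizontal part of $Y$ is $Y_\rho D\rho$ with $Y_\rho\le0$, and $Y_\rho e^\varphi$ is integrable on $\Gamma$.
\item In $\cC$ we have $e^\varphi|Y|\to0$ as $|x_3|\to\infty$.
\item Near $p$, the field is a positive multiple of $-(x-p)/|x-p|^2$, up to an error $O(|\log|x-p||)$.
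\end{enumerate}

\emph{Case }(II). By symmetry we may assume $p=-d\vv$ with $d\ge0$. Let $U_c$ be the function \eqref{eq:green} with $\sigma=1$ and pole $c\vv$. On $\{x_3\le0\}$ put
$$Y:=e^d\,DU_{-d}+DU_d+\int_d^\infty DU_c\,dc .$$
For bounded $\rho$ and $c-x_3\ge1$, both $DU_c$ and $D^2U_c$ are $O((c-x_3)^{-3/2})$. So the integral converges in $C^1$ away from $p$.

Write $U_c=e^{(c-x_3)/2}k(\rho,x_3-c)$, where $k(\rho,t)$ is even in $t$. Since $\partial_3U_c=-\partial_cU_c$, the third component of the integral is $U_d$. On the plane $x_3=0$ we therefore have
$$Y_3=e^{d/2}\Big\{\big(k_t-\tfrac12k\big)+\big(-k_t-\tfrac12k\big)+k\Big\}(\rho,d)=0 .$$
As $Y$ is a gradient, it extends by reflection to a $C^1$ field away from $\pm p$. All coefficients in its definition are positive, so (i)--(iv) hold again, with (iv) at both poles.

\smallskip
In both cases, insert $Y$ into \eqref{eq:var}, cut off near the poles and for large $|x_3|$. Then remove the cutoffs. By (iii) there is no contribution from infinity. By (iv) and the monotonicity formula, the poles contribute $-\kappa\,\Theta(V,p)$, where $\kappa>0$ does not depend on $V$. Using (i) and (ii) we obtain
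$$\kappa\,\Theta(V,p)+\int Qe^\varphi\,dV=\int_\Gamma|Y_\rho|\langle D\rho,\eta\rangle e^\varphi\le\int_\Gamma|Y_\rho|e^\varphi .$$
The same identity holds for $\X\cap\cC$, for which $\Theta=2$, $Q=0$ and $\eta=D\rho$. So the right-hand side equals $2\kappa$.

Suppose that $\Theta(V,p)\ge2$. Then $\Theta(V,p)=2$ and $Q=0$ almost everywhere. By (i), $V$ is stationary in the euclidean sense away from $\Gamma$, and $x-p$ is tangent to it almost everywhere. Let $\psi\ge0$ be smooth away from $p$, homogeneous of degree zero about $p$, and zero in a conical neighborhood of $\X$. Testing with the fields $\psi\,\chi(|x-p|)(x-p)$ shows that $r^{-2}\int_{\B_r(p)}\psi\,dV$ is constant in $r$. The area of $V$ grows linearly, so this constant is zero.

Thus $V$ is supported in $\X\cap\cC$. By the constancy theorem and the symmetries, the four strips have the same constant multiplicity. It equals one because $\Theta(V,p)=2$.
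\end{proof}

\section{Proof of the theorem}\label{sec:proof}

Fix $\theta$, and put
$$s:=x_1\cos\theta+x_2\sin\theta,\qquad \ell:=x_2\cos\theta-x_1\sin\theta .$$
On the quadrant $\{x_1\ge0,\ x_2\ge0\}$ we have $|\ell|=\dist(\cdot,\X)$. In the first three steps $R$ is fixed, and so large that $a,b>1$.

\medskip
{\bf STEP 1:} We find towers with a long stretch close to the cross.

Let $N$ be a large power of $2$ and let $T=N^2$. Choose an even, $2T$-periodic weight $\varphi_N$ such that $0\le\varphi_N'\le1$ on $[0,T]$ and
$$|\varphi_N''|\le2/\sqrt N\ \text{ on }[0,\sqrt N],\qquad \varphi_N'=1\ \text{ on }[\sqrt N,T-1/N].$$
By Lemma \ref{lem:exist} there is a tower $S_N$ of order $N$ for these data. Let $\varrho_N$ be its opening and $F_N$ its flux. The function $F_N$ is even, and it is non-decreasing on $[0,T]$.

\begin{claim}\label{cl:cross}
Along a subsequence there are heights $t_N\in[0,T]$ such that $S_N-t_N\vv\to\X\cap\cC$.
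\end{claim}

{\it Proof of the claim.} Suppose not. Take any points $q_N\vv\in S_N$ with $0<q_N<T$, and pass to a subsequence. If $T-q_N\to\infty$, then case (I) of Lemma \ref{lem:limit} applies to $S_N-q_N\vv$. If $T-q_N$ is bounded, then case (II) applies to $S_N-T\vv$. In both cases the limit has density less than $2$ along the axis.

By Theorem \ref{thm:allard} there is therefore an $r\in(0,1)$ with the following property. For large $N$, in the ball of radius $r$ about any of its points on the axis, $S_N$ is a single graph of slope at most $1$ over its horizontal tangent plane. In particular these points are at least $r$ apart. So $N-O(\sqrt N)$ of them have heights in $[\sqrt N+1,T-2]$. Each of those contributes a fixed positive amount to the integral of $\varphi_N'\nu_3^2$ over the quarter. By Lemma \ref{lem:area}(c), this integral over $\{0<x_3<T\}$ is at most $a+b$. For large $N$ this is a contradiction, and the claim is proved.

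\smallskip
The cross meets the mirrors only along the axis. Hence, by Hausdorff convergence,
\begin{equation}\label{eq:small}
\varrho_N(t_N+\cdot)\to0\quad\text{locally uniformly.}
\end{equation}

\medskip
{\bf STEP 2:} We show that the tower opens up below $t_N$.

On the quarter we have $0\le s\le R$. Since $\nu_1\nu_2\le0$, we also have $|\nabla s|\ge\min\{\cos\theta,\sin\theta\}$. Consider the barriers
$$w_\pm:=2\cos(s/R)\,e^{\pm\mu x_3}\ \ge\ e^{\pm\mu x_3}.$$
At heights where $\varphi'=1$, equation \eqref{eq:coord} gives
\begin{equation}\label{eq:barrier}
\cL w_\pm\le\Big(-\frac{|\nabla s|^2}{R^2}+\mu^2+\mu+\frac{4\mu}R\Big)w_\pm<0,
\end{equation}
once $\mu=\mu(R,\theta)>0$ is small. Along the mirrors, the outer conormal derivative of $w_\pm$ is non-negative.

\begin{claim}\label{cl:open}
For large $N$ in the subsequence, there is a height $u_N$ with $\sqrt N+N/4\le u_N<t_N$ and $\varrho_N(u_N)>1$.
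\end{claim}

{\it Proof of the claim.} The tower meets the axis at only $N$ heights in $(0,T)$. So some interval
$$[u_N-N/4,\,u_N+N/4]\subset[\sqrt N,T-1]$$
contains none of them. On this interval $\gamma$ stays in one mirror. We treat $\Pi_1$; the other case is symmetric.

The function $b-x_2\in[0,b]$ is $\cL$-harmonic. It vanishes on the edge and has zero conormal derivative along $\Pi_1$. By \eqref{eq:barrier}, the maximum principle and Hopf's lemma,
$$b-x_2\le b\,e^{-\mu N/4}\big(e^{-\mu u_N}w_++e^{\mu u_N}w_-\big)$$
on this part of the quarter. Hence $\varrho_N(u_N)\to b>1$, and every limit of $S_N-u_N\vv$ is an integral varifold supported in the planes $x_2=\pm b$.

Let $\chi\ge0$ be continuous, supported in $[-1,1]$, with integral $1$. By the coarea formula and Lemma \ref{lem:shape}(a),
\begin{align*}
\int\chi(t-u_N)F_N(t)\,dt&=\frac14\int_{S_N}\chi(x_3-u_N)|\nabla x_3|^2\\
&=\frac14\int_{S_N}\chi(x_3-u_N)|\nu_2|+o(1)\le a+o(1).
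\end{align*}
On the other hand, Claim \ref{cl:cross} gives $\int\chi(t-t_N)F_N\,dt\to R>a$. By \eqref{eq:small} we have $|t_N-u_N|\to\infty$. The monotonicity of $F_N$ now forces $u_N<t_N$. This proves the claim.

\medskip
{\bf STEP 3:} We choose the origin and prove an estimate that does not depend on $R$.

Let $z_N$ be the largest height in $[u_N,t_N]$ at which $\varrho_N=1$. Then $t_N-z_N\to\infty$ by \eqref{eq:small}, and $z_N-\sqrt N\to\infty$. Fix $h\ge\max\{R,2\}$ with $Re^{-\mu h/2}\le1$. Take $N$ large, and put $M_R:=S_N-z_N\vv$. This surface is a translator in $\{|x_3|\le h\}$, and its opening $\varrho_R$ satisfies
\begin{equation}\label{eq:norm}
\varrho_R(0)=1,\qquad \varrho_R\le1\ \text{ on }[0,h].
\end{equation}

\begin{claim}\label{cl:dist}
There is a universal constant $C_0$ such that $\dist(\cdot,\X)\le C_0$ on $M_R\cap\{0\le x_3\le h/2\}$.
\end{claim}

{\it Proof of the claim.} Let $m(t)$ be the maximum of $\dist(\cdot,\X)$ on $M_R\cap\{x_3=t\}$. Consider the part of the quarter with $0\le x_3\le h$. There $\cL\ell=0$ and $\cL e^{-x_3}=-\nu_3^2e^{-x_3}\le0$. Moreover $|\ell|\le R$ everywhere, $|\ell|\le1$ on the mirrors, and $\ell=0$ on the edge. The maximum principle gives
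$$|\ell|\le1+m(0)e^{-x_3}+Re^{-\mu h}w_+ .$$
Hence
\begin{equation}\label{eq:m}
m(t)\le3+m(0)e^{-t}\qquad\text{for }0\le t\le h/2 .
\end{equation}

Let $r_*$ be the radius of the bowl soliton at height $1$ above its vertex. We show that $m(0)\le m(1)+r_*$. Otherwise there is a point $q\in M_R$ at height $0$ with $\dist(q,\X)>m(1)+r_*$. For $0\le c\le1$, take the part in $\{x_3\le1\}$ of the bowl with vertex $q+c\vv$. These caps stay at distance greater than $m(1)$ from $\X$. So they miss both $\Gamma$ and $M_R\cap\{x_3=1\}$. The cap with $c=1$ misses $M_R$, while the cap with $c=0$ contains $q$. At the largest $c$ for which the cap meets $M_R$, the contact is interior and one-sided. By the tangency principle the whole cap lies in $M_R$, including its rim at height $1$. This is a contradiction.

Together with \eqref{eq:m}, this gives $(1-e^{-1})\,m(0)\le3+r_*$. A second use of \eqref{eq:m} proves the claim.

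\medskip
{\bf STEP 4:} We let $R\to\infty$ and compute the entropy of the limit.

By Lemma \ref{lem:area} and Theorem \ref{thm:allard}, a sequence $M_{R_j}$ with $R_j\to\infty$ converges to a translating varifold $V$. It is symmetric in both mirrors. For all $p$ and $r$, the area of $V$ in $\B_r(p)$ is at most $Cr^2$, and
\begin{equation}\label{eq:diss}
\int_{\B_r(p)}\nu_3^2\,dV\le Cr .
\end{equation}
In $\{x_3>0\}$ the support of $V$ lies within distance $C_0$ of $\X$. By \eqref{eq:norm}, the support contains a point of a mirror at distance $1$ from the axis. Therefore
\begin{equation}\label{eq:notX}
V\ne\X .
\end{equation}

For $t>0$ put $\varrho(t):=\limsup_j\varrho_{R_j}(t)\le1$. The support of $V$ contains a point of a mirror at height $t$ with $\rho=\varrho(t)$. Let $\chi(\rho,x_3)\ge0$ be continuous with compact support in $\{\rho>0\}$. Then \eqref{eq:proj} and Fatou's lemma give
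\begin{equation}\label{eq:proj2}
4\int_0^\infty\!\!\int_{\varrho(t)}^\infty\chi\,d\rho\,dt\ \le\ \int\chi\,|\nu_\vartheta|\,dV\ \le\ 4\int_\R\int_0^\infty\chi\,d\rho\,dt .
\end{equation}

\begin{claim}\label{cl:entropy}
As $r\to\infty$, the varifolds $r^{-1}(V-r^2\vv)$ converge to $\X$. Moreover $\lambda(V)=2$.
\end{claim}

{\it Proof of the claim.} Let $W$ be a subsequential limit. It is supported in $\X$, and by the area bound it has no mass on the axis.

Take a cutoff function whose support misses the plane of $\X$ other than $\{\ell=0\}$. Let $\zeta$ be its composition with $x\mapsto(x-r^2\vv)/r$. For large $r$ we have $|\ell|\le C_0$ on the part of the support of $V$ where $\zeta\ne0$. The euclidean first variation in the direction $\zeta\ell\,D\ell$, together with $|\mathbf H|=|\nu_3|$ and \eqref{eq:diss}, gives
$$\int\zeta|\nabla\ell|^2\,dV\le C_0\int\big(|D\zeta|+\zeta|\nu_3|\big)\,dV=O(r^{3/2})=o(r^2).$$
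The same holds for the other plane by symmetry. So the tangent planes of $W$ are those of $\X$, and $|\nu_\vartheta|=1$ almost everywhere on $W$. Rescaling \eqref{eq:proj2} and using the symmetries, we find $W=\X$.

Because of the area bound, it follows that $\Phi_p(\tau)\to2$ as $\tau\to\infty$, for every $p$. By \eqref{eq:huisken}, $\lambda(V)=2$. This proves the claim.

\medskip
{\bf STEP 5:} We prove that $V$ is a smooth connected surface. The following alternative is the analogue for translators of a known fact about minimal surfaces of density two; see \cite[Section 2]{bi}.

\begin{claim}\label{cl:alt}
Let $W$ be a translating varifold with $\lambda(W)\le2$, symmetric in both mirrors. Suppose that in $\{x_3>0\}$ its support lies within bounded distance of $\X$. Then either $W=\X$, or $\Theta(W,p)<2$ for all $p$.
\end{claim}

{\it Proof of the claim.} If $\Theta(W,p)\ge2$, then $\Phi_p$ is constant. By \eqref{eq:huisken}, $\nu_3=0$ and $\langle x-p,\nu\rangle=0$ almost everywhere. So $W$ is a stationary cone with vertex $p$, invariant under vertical translations. Its support is a union of vertical half-planes. Since they stay within bounded distance of $\X$, they lie in $p+\X$. The support is also invariant under the half-turn about the axis, so they lie in $\X$. The constancy theorem, the symmetries and the entropy bound now give $W=\X$. This proves the claim.

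\smallskip
By \eqref{eq:notX}, Claim \ref{cl:alt} and Theorem \ref{thm:allard}, the varifold $V$ is a smooth, properly embedded translator $M$ of multiplicity one. The convergence $M_{R_j}\to M$ is smooth.

For each component of $M$, the limit of $\Phi_p(\tau)$ as $\tau\to\infty$ does not depend on $p$. By \eqref{eq:huisken} it is at least $1$, with equality only for a plane. These limits add up to $2$. If $M$ were disconnected, it would thus consist of two parallel planes, contrary to Claim \ref{cl:entropy}. So $M$ is connected, and part (b) of the theorem holds.

\medskip
{\bf STEP 6:} We show that $M$ is asymptotic to $\X$ at the top. Put
$$J_k(t):=\int_{M\cap\B_k(t\vv)}\nu_3^2 .$$

\begin{claim}\label{cl:crit}
If $t_i\to\infty$ and $J_k(t_i)\to0$ for every $k$, then $M-t_i\vv\to\X$ and $\varrho(t_i)\to0$.
\end{claim}

{\it Proof of the claim.} Let $W$ be a subsequential limit. It satisfies the hypotheses of Claim \ref{cl:alt}, it is non-zero because $\varrho\le1$, and $\nu_3=0$ on it. If $W\ne\X$, then $W$ is smooth and embedded, so it is a union of disjoint vertical planes. Each of them is parallel to a plane of $\X$ and therefore crosses its own mirror image. This is impossible. Hence $W=\X$, and $\varrho(t_i)\to0$ by Hausdorff convergence.

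\begin{claim}\label{cl:J}
For every $k$, we have $J_k(t)\to0$ as $t\to\infty$.
\end{claim}

{\it Proof of the claim.} We first show that $\varrho$ is small on average. For $r\ge1$, let $\chi(\rho)$ and $\zeta(x_3)$ be cutoffs at the scales $r$ and $r^2$. The support of $\chi\zeta$ is covered by $O(r)$ balls of radius $r$, so $M$ has area $O(r^3)$ in it. Multiply $\Delta x_3=\nu_3^2$ by $\chi^2\zeta$ and integrate by parts. Since $|\langle\nabla\rho,\nabla x_3\rangle|\le|\nu_3|$, Young's inequality gives
\begin{equation}\label{eq:tube}
\int_{M\cap\{\rho\le r,\ |x_3|\le r^2\}}\nu_3^2\le C\int_M\big(\chi^2|\zeta'|+\zeta\,|\chi'|^2\big)\le Cr .
\end{equation}
Let $\delta>0$. By Claim \ref{cl:crit} there is an $n$ such that $J_n(t)\ge1/n$ whenever $t\ge n$ and $\varrho(t)>\delta$. By \eqref{eq:tube}, $\int_0^tJ_n=O(\sqrt t)$. So the set $\{\varrho>\delta\}\cap[0,t]$ has measure $O(\sqrt t)$. As $\delta$ is arbitrary and $\varrho\le1$,
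\begin{equation}\label{eq:avg}
\int_0^t\varrho=o(t).
\end{equation}

Now let $\Phi=\Phi_p$ with $p=0$. The left inequality in \eqref{eq:proj2} gives
$$2-\Phi(\tau)\le Ce^{-\tau/4}+\frac1{\pi\tau}\int_0^\infty e^{-(z-\tau)^2/4\tau}\varrho(z)\,dz .$$
Average over $\tau\in[t/4,t/2]$. The heights $z>t$ contribute an exponentially small amount. By the monotonicity of $\Phi$ and \eqref{eq:avg},
$$2-\Phi(t/2)\le Ce^{-t/C}+Ct^{-3/2}\int_0^t\varrho=o(t^{-1/2}).$$

Finally, let $x\in\B_k(t\vv)$ and $t\le\tau\le t+\sqrt t$. Then the exponential factor in \eqref{eq:huisken} is bounded below, and $(x+\tau\vv)/2\tau=\vv+O(t^{-1/2})$. Integrating \eqref{eq:huisken} over these $\tau$, we obtain
$$J_k(t)\le C\sqrt t\,\big(2-\Phi(t/2)\big)+O(1/t)\longrightarrow0 .$$
This proves the claim.

\smallskip
Claims \ref{cl:crit} and \ref{cl:J} give condition (a) of Definition \ref{def:asym}. To prove condition (b), let $\delta>0$. At positive heights, $M$ meets the mirrors within bounded distance of the axis. By Hausdorff convergence there is then a $t_0>0$ such that $|\ell|\le\delta$ on $M\cap(\Pi_1\cup\Pi_2)\cap\{x_3\ge t_0\}$.

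The inequality $\nu_1\nu_2\le0$ passes to the quarter of $M$. So for any $R$, the estimate \eqref{eq:barrier} holds on the part of this quarter with $s\le R$. On the compact part with $s\le R$ and $t_0\le x_3\le h$, the maximum principle gives
$$|\ell|\le\delta+C_0e^{t_0-x_3}+C_0\,s/R+C_0e^{-\mu h}w_+ .$$
Let $h\to\infty$ and then $R\to\infty$. We obtain $\dist(\cdot,\X)\le\delta+C_0e^{t_0-x_3}$ on $M\cap\{x_3\ge t_0\}$. This proves part (a) of the theorem.

\medskip
{\bf STEP 7:} It remains to prove part (c). Let $t_i\to\infty$. The translators $M-t_i\vv$ converge in $\B_1(0)$ to $\X$, which is not a smooth surface. By Theorem \ref{thm:white}, their genus in this ball cannot stay bounded.

Suppose that their curvature stayed bounded in this ball. Choose a point on each plane of $\X$, off the axis but very close to the origin. The surfaces would contain graphical discs, of a radius fixed by the curvature bound, whose centers tend to these two points. The limits of the discs are $C^1$ discs in $\X$, so they lie in the respective planes and cross transversally along the axis. Then $M$ would intersect itself, which it does not.

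The sequence $t_i$ was arbitrary, so both the genus and the curvature tend to infinity. The proof of the theorem is complete. \qed

\end{document}
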